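\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\title[Seidel Representation in Families]{Seidel Representation in Families and Cohomological Splitting of Hamiltonian Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
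For a compact symplectic orbifold $(\X,\omega)$, we extend the Seidel representation of Tseng and Wang to a ring homomorphism from the homology of the loop space $\Omega Ham(\X,\omega)$ to orbifold quantum cohomology, and we construct Seidel isomorphisms over families of rational curves with singular members. We deduce that every Hamiltonian bundle with fiber $\X$, over any base, splits in rational cohomology, twisted sectors included. When $\X$ is a manifold this proves the c-splitting conjecture of Lalonde and McDuff.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection*{Results}
This paper extends the Seidel representation of a compact symplectic orbifold $(\X,\omega)$ from bundles over one sphere to bundles over families of rational curves. Tseng and Wang \cite{TW} constructed a group homomorphism
\begin{equation}\label{TWmap}
\cS:\pi_1(Ham(\X,\omega))\to QH^*_{orb}(\X,\Lambda)^\times
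\end{equation}
by counting holomorphic sections of the bundle over $S^2$ that a Hamiltonian loop defines. The target is the group of units of the quantum ring $H^*(I\X;\Q)\otimes\Lambda$, where $I\X$ is the inertia orbifold and $\Lambda$ is a Novikov ring. As in \cite[\S 3]{TW}, we take $\X$ to be effective.

We replace $S^2$ by a holomorphic family $C\to W$ with general fiber $\PP^1$ and two disjoint sections $x_1,x_2$ (Definition \ref{deffamily}). The family may have singular fibers, and $W$ may be noncompact. For a Hamiltonian orbifiber bundle $\E\to C$ with fiber $\X$, put $\E_i=x_i^*\E$. Our first result is the following.

\begin{thm}[= Corollaries \ref{ringhom} and \ref{iso}]\label{mainA}
\hfill
\begin{enumerate}
\item The map \eqref{TWmap} extends to a homomorphism of unital rings
$$\cS:H_*(\Omega Ham(\X,\omega);\Q)\to QH^{-*}_{orb}(\X,\Lambda),$$
where the source carries the Pontryagin product.
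\item For every $\E\to C\to W$ as above, counting curves defines an isomorphism of $H^*(W;\Lambda)$-modules
$$\cS_\E:H^*(I\E_1;\Lambda)\to H^*(I\E_2;\Lambda).$$
Over a general point $w\in W$ it restricts to quantum multiplication by the Seidel element of $\E|_{C_w}$.
\end{enumerate}
\end{thm}

The main theorem of \cite{TW} is the degree zero part of (1). For manifolds, the best known consequence of the Seidel representation is that Hamiltonian bundles over $S^2$ split in rational cohomology. The operators in (2) allow us to remove every restriction on the base.

\begin{thm}[see Section \ref{secsplit}]\label{mainB}
Let $\E\to B$ be a Hamiltonian orbifiber bundle with fiber $\X$ over a connected manifold. Then $H^*(I\E;\Q)\to H^*(I\X;\Q)$ is surjective. Consequently there is an isomorphism of $H^*(B;\Q)$-modules
$$H^*(I\E;\Q)\cong H^*(B;\Q)\otimes H^*(I\X;\Q).$$
\end{thm}

\begin{cor}[the Lalonde--McDuff conjecture]\label{mainC}
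Let $(X,\omega)$ be a closed connected symplectic manifold. For every bundle $X\to E\to B$ with structure group $Ham(X,\omega)$ over a connected CW complex, $H^*(E;\Q)\cong H^*(B;\Q)\otimes H^*(X;\Q)$ as $H^*(B;\Q)$-modules.
\end{cor}

The link between Theorems \ref{mainA} and \ref{mainB} is a topological statement. It says that, as far as rational homology is concerned, every simply connected manifold is swept out by rational curves through one point.

\begin{thm}[see Section \ref{secconn}]\label{mainD}
Let $B$ be a compact simply connected manifold, possibly with boundary. There are a family of rational curves $C\to W$ with sections $x_1,x_2$ and a smooth map $f:C\to B$ such that $f\circ x_1$ is null-homotopic and $f\circ x_2$ is surjective on rational homology.
\end{thm}

To prove it, we build from nodal discs in $B$ an $S^1$-equivariant fibration over the universal cover of the free loop space. The nodes force it to split over the Borel constructions of certain fixed points, indexed by $\pi_2(B)$. Once the equivariant parameter is inverted, the equivariant cohomology of the base becomes a polynomial ring, in whose spectrum these points are Zariski dense. It follows that the fibration splits over all constant loops.

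\subsection*{Motivations}
The representation \eqref{TWmap} originates with Seidel \cite{Se}, and McDuff \cite{M} defined it for all closed symplectic manifolds; an integral version is given in \cite{BX}. For monotone manifolds, the ring homomorphism in Theorem \ref{mainA}(1) is due to Savelyev \cite{Sa}; see also \cite{Ch}. Operators of the kind in Theorem \ref{mainA}(2), for $\PP^1$-bundles that come from torus actions, are known as shift operators \cite{I}, \cite{Ca}.

Our main motivation is the question of Lalonde and McDuff \cite{LM} whether all Hamiltonian bundles split in rational cohomology. Splitting over $S^2$ was proved in \cite{LMP} and \cite{M}. In \cite{LM} it was extended to spheres, coadjoint orbits, blow-ups of products of projective spaces, and bases of dimension at most three. It also holds for special fibers, such as those with the hard Lefschetz property \cite{Bl}, those of dimension four \cite{K1}, nilmanifolds \cite{St} and aspherical manifolds \cite{K2}; see also \cite{Ha}. Abouzaid, McLean and Smith \cite{AMS} proved integral splitting over $S^2$.

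The work closest to ours is that of Hyvrier \cite{Hy} and of Bai, Pomerleano and Xu \cite{BPX}. Following a proposal in \cite{LM}, they deduce splitting from the Seidel representation for classes of rationally connected symplectic bases. We use the same mechanism, with Theorem \ref{mainD} in place of any hypothesis on the base. To our knowledge the general conjecture had remained open. Rational coefficients cannot be replaced by an arbitrary field \cite[\S 6]{BPX}.

Several other ingredients have earlier sources. The degeneration in \S\ref{secdeg} is McDuff's \cite{M}, and the vertical obstruction spaces in Lemma \ref{charts} follow \cite[\S 3.3]{TW}. The computation in Lemma \ref{dense} is a variant of a theorem of Goodwillie \cite{G}. The principle that nodes trivialize a circle action goes back to Kontsevich and was proved for operads by Drummond-Cole \cite{D}. We implement it by a version of Quillen's small object argument. Like \cite{TW}, we rely on the Gromov--Witten theory of Chen and Ruan \cite{CR}. We do not assume the main theorem of \cite{TW}.

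\subsection*{Outline}
Section \ref{secbundles} introduces the bundles and the families of curves. Section \ref{secseidel} recalls the Gromov--Witten theory that we need, defines the Seidel operators and states their properties, which are proved in Section \ref{secproofs}. Section \ref{secconn} proves Theorem \ref{mainD} and uses no symplectic geometry. Section \ref{secsplit} combines the two parts.

\section{Hamiltonian Orbifiber Bundles and Chains of Spheres}\label{secbundles}
Throughout, $(\X,\omega)$ is compact, connected and effective, so that $Ham(\X,\omega)$ may be treated as an ordinary group. Coefficients are rational unless indicated. The cohomology of an orbifold is that of its coarse space.

A Serre fibration $F\to E\to B$ over a path connected base is {\em c-split} if $H^*(E)\to H^*(F)$ is surjective or, equivalently, if $H_*(F)\to H_*(E)$ is injective.

\subsection{Hamiltonian Orbifiber Bundles}
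A {\em smooth family} in $Ham(\X,\omega)$, parametrized by a manifold $U$, is a smooth map $U\times\X\to\X$ which is a Hamiltonian diffeomorphism for each point of $U$ and whose derivatives along $U$ are Hamiltonian vector fields.

\begin{defn}
A {\em Hamiltonian orbifiber bundle} $p:\E\to B$ over a manifold $B$ is a bundle glued from products $U_i\times\X$ by a cocycle of smooth families in $Ham(\X,\omega)$.
\end{defn}

The same cocycle makes $I\E\to B$ a bundle with fiber $I\X$. By a partition of unity, $\E$ has a connection whose local forms $A_i$ take values in functions of mean zero on $\X$. With the appropriate sign convention, the forms $\omega+dA_i$ patch to the closed {\em coupling form} $\widehat\omega$, as in \cite{GLS}. The classes $[\widehat\omega]$ and $c_1^v=c_1(T^{vert}\E)$ are independent of choices and commute with pullback.

\subsection{Families of Hamiltonian Loops}
A {\em family of based loops} over $W$ is a smooth family $\gamma$ parametrized by $W\times S^1$ with $\gamma(w,1)=Id$. Such families form a group under pointwise composition, with unit $e$. We give $\Omega Ham(\X,\omega)$ the homotopy type which represents them, so that homotopy classes of maps from $W$ are smooth homotopy classes of families \cite[\S 2.4]{MW}. Its group of components is the group $\pi_1(Ham(\X,\omega))$ of \cite[\S 2.3]{TW}.

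Let $\E_\gamma\to W\times\PP^1$ be glued from the product bundles over $|y|\le 1$ and $|y|\ge1$, by identifying $(w,y,x)$ on the second piece with $(w,y,\gamma(w,y)x)$ on the first. Every Hamiltonian orbifiber bundle over $\PP^1$ arises in this way, with $W$ a point.

\subsection{Families of Rational Curves}
We say that a manifold has {\em finite type} if it is the interior of a compact manifold with possibly empty boundary.

\begin{defn}\label{deffamily}
A {\em family of rational curves} is a proper surjective holomorphic map $\pi:C\to W$ of connected K\"ahler manifolds, with $W$ of finite type, whose fibers over the set $W^\circ$ of regular values are isomorphic to $\PP^1$. It is equipped with disjoint holomorphic sections $x_1,\dots,x_k$.
\end{defn}

\begin{defn}
A {\em chain} over a topological space $Y$ is a sequence of Hermitian line bundles and linear maps, which are allowed to vanish:
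$$N_0\xrightarrow{\tau_1}N_1\xrightarrow{\tau_2}\cdots\xrightarrow{\tau_n}N_n.$$
Its {\em curve} $C\to Y$ consists of the tuples $(y_0,\dots,y_n)$ over a common point of $Y$, with $y_i=[u_i:v_i]\in\PP(N_i\oplus\C)=N_i\cup\{\infty\}$, such that $u_iv_{i-1}=\tau_i(u_{i-1})v_i$ for all $i$. We abbreviate these equations to $y_i=\tau_iy_{i-1}$. The curve has two sections $0=(0,\dots,0)$ and $\infty=(\infty,\dots,\infty)$.
\end{defn}

The equations have the following two consequences.
\begin{equation}\label{determine}
\begin{aligned}
&\text{If $y_{i-1}\ne\infty$, then $y_{i-1}$ determines $y_i$, and $y_i\neq\infty$.}\\
&\text{If $y_i\neq0$, then $y_i$ determines $y_{i-1}$, and $y_{i-1}\ne0$.}
\end{aligned}
\end{equation}
In particular $C$ is the union of $D=\{|y_n|\le1\}$ and a bundle of ordinary discs $\{|y_n|\ge1\}$ centered at $\infty$. They meet along $\partial D=\{|y_n|=1\}$, which is the unit circle bundle $S(N_n)$.

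\begin{lem}\label{thicken}
Let $C_Z$ be the curve of a chain over a connected finite complex $Z$. Let $f:C_Z\to B$ be a continuous map to a manifold, with $f\circ0$ constant. Then there are a family of rational curves $C\to W$ with sections $x_1,x_2$, an embedding $Z\subset W$, and a smooth map $f':C\to B$, such that $f'\circ x_1$ is null-homotopic and $f'\circ x_2|_Z$ is homotopic to $f\circ\infty$.
\end{lem}
\begin{proof}
Classify the $N_i$ by a map $Z\to(\PP^M)^{n+1}$, and let $O_i$ be the corresponding tautological bundles. Let $W'$ be the product of $\C^m$ with the total space of $\bigoplus_i\mathrm{Hom}(O_{i-1},O_i)$. An embedding $Z\subset\C^m$ and the maps $\tau_i$ embed $Z$ in $W'$. The given chain is then the restriction of the tautological algebraic chain over $W'$. Let $C'\to W'$ be the curve of the latter. It is a projective morphism, and a $\PP^1$-bundle where no $\tau_i$ vanishes.

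The variety $C'$ is covered by the open sets $\{y_{i-1}\ne0,\ y_i\ne\infty\}$ for $0\le i\le n+1$, where conditions on $y_{-1}$ and $y_{n+1}$ are omitted. Trivialize the $O_i$ locally. By \eqref{determine}, for $1\le i\le n$ the functions $y_{i-1}^{-1}$, $y_i$ and $\tau_j$ ($j\neq i$) are coordinates on the $i$-th set relative to $\C^m\times(\PP^M)^{n+1}$, and $\tau_i=y_iy_{i-1}^{-1}$. On the two extreme sets, the coordinates are the $\tau_j$ together with $y_0$ or $y_n^{-1}$. Hence $C'$ is smooth and quasi-projective, and so K\"ahler.

As $B$ is an absolute neighborhood retract, $f$ extends to a neighborhood of $C_Z$ in $C'$. By properness this neighborhood contains $C=C'|_W$ for some connected open set $W\supset Z$ of finite type. If $W$ is small, the section $0$ maps into a contractible subset of $B$. Take $x_1=0$ and $x_2=\infty$, and let $f'$ be a smooth approximation of the extension.
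\end{proof}

\section{Seidel Representation in Families}\label{secseidel}
\subsection{Review of Orbifold Gromov--Witten Invariants}\label{secGW}
Let $\Y$ be a compact symplectic orbifold with a tame almost complex structure $J$, and let $\mathcal I$ be the involution of $I\Y$. We use the following results of \cite[Theorem 2.3.8 and \S 3]{CR}, which build on \cite{FO}.
\begin{enumerate}
\item[(G1)] Genus zero orbifold stable maps with $k$ marked points and bounded energy form a compact space.
\item[(G2)] This space has an oriented Kuranishi structure. A chart at $u$ consists of the nearby solutions of $\bar\partial u'\in E$, where the obstruction space $E$ is invariant under automorphisms and spans the cokernel of the linearization $D_u$. The resulting invariants $\langle\alpha_1,\dots,\alpha_k\rangle^\Y_{0,k,\sigma}$ do not depend on $J$, the obstruction spaces or the multisections.
\item[(G3)] The divisor axiom holds for untwisted classes, and the splitting axiom holds. The latter computes the invariant in which the cross-ratio $\lambda\in\Mbar_{0,4}$ of four marked points $p_1,\dots,p_4$ is also prescribed. It equals the sum of the invariants of pairs of stable maps of total class $\sigma$, the first carrying $p_1,p_2$ and the second $p_3,p_4$. Each of the two maps has one extra marked point, and the extra points are constrained by the class of the graph of $\mathcal I$ in $I\Y\times I\Y$.
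\end{enumerate}

Our targets need not be compact, but the curves that we count stay in compact sets. To be precise, each insertion, including the one on $\Mbar_{0,4}$, comes with a closed support. We call the problem {\em confined} if the stable maps of class $\sigma$ whose marked points and cross-ratio lie near these supports all have image in one compact subset of $\Y$.

In a confined problem (G1)--(G3) remain valid, for the following reason. The proof of (G1) uses only the energy bound and a compact set containing the images. So the maps meeting the supports form a compact set $K$. A chart at $u$ depends only on a neighborhood of the image of $u$, and finitely many charts cover a compact neighborhood of $K$. The zero set of a small transversal multisection is a rational chain whose boundary misses the common preimage of the supports. The product of the insertions is a class relative to the complement of that preimage, so it can be evaluated on this chain. The cobordisms that prove (G2) and (G3) are built in such charts, and their additional boundary misses that preimage as well.

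Let $\Lambda^{univ}$ be the field of series $\sum r_it^{\kappa_i}$ with $r_i\in\Q$ and real $\kappa_i\to\infty$. Put $\Lambda=\Lambda^{univ}[q^{\Q}]$ with $\deg q=2$. Write $H=H^*(I\X)$, and let $(a,b)=\int a\cup\mathcal I^*b$ be the orbifold Poincar\'e pairing. The product of $QH^*_{orb}(\X,\Lambda)=H\otimes\Lambda$ is given by
$$(a*b,c)=\sum_A\langle a,b,c\rangle^\X_{0,3,A}\,q^{c_1(A)}t^{\omega(A)}.$$
It is associative, supercommutative and unital.

\subsection{$J$-holomorphic Curves over a Family}
Let $p:\E\to C$ be a Hamiltonian orbifiber bundle over a family of rational curves $\pi:C\to W$. Put $\E_i=x_i^*\E$ and $\E_w=\E|_{C_w}$, and let $\iota_i:I\E_i\to I\E$ be the inclusions. Choose $J$ on $\E$ which is compatible with $\omega$ on the fibers, preserves the horizontal spaces and makes $p$ holomorphic. Over any relatively compact open subset of $W$, the form $\widehat\omega+c\,p^*\omega_C$ tames $J$ for large $c$.

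Call $\sigma\in H_2(\E;\Z)$ a {\em section class} if $p_*\sigma=[C_w]$ for $w\in W^\circ$. A stable map in a section class projects to a null-homologous holomorphic curve in the K\"ahler manifold $W$. It therefore lies over a single point of $W$. Since $\pi p$ is proper, one compactly supported insertion makes the problem confined.

For $a_i\in H^*(I\E_i)$ with $i<k$, and $a_k\in H^*_c(I\E_k)$, we may thus define
$$\langle a_1,\dots,a_k\rangle_\E=\sum_{\sigma}\langle\iota_{1*}a_1,\dots,\iota_{k*}a_k\rangle^\E_{0,k,\sigma}\;q^{c_1^v(\sigma)}t^{\widehat\omega(\sigma)},$$
where the sum is over section classes. The energy of $\sigma$ differs from $\widehat\omega(\sigma)$ by a constant, and the dimension formula allows only finitely many values of $c_1^v(\sigma)$. So the sum lies in $\Lambda$ by (G1).

\begin{lem}\label{charts}
Let $u:\Sigma\to\E$ be a genus zero stable map. Suppose that $v=p\circ u$ has degree one onto a smooth rational curve $R\subset C$ with normal bundle $\mathcal O^{a}\oplus\mathcal O(-1)^{b}$. Then the obstruction space at $u$ can be chosen with values in $T^{vert}\E$, so that the resulting chart $V$ has the following properties.
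\begin{enumerate}
\item Every element of $V$ projects to a holomorphic map of degree one onto a deformation $R'$ of $R$.
\item The induced map from $V$ to the smooth $a$-dimensional deformation space of $R$ is a submersion. Its fiber over $R'$ is a chart for stable maps to $\E|_{R'}$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $p$ is holomorphic, $D_u$ preserves $u^*T^{vert}\E$ and induces $\bar\partial$ on the quotient $v^*TC$. The components contracted by $v$ form trees of rational curves, so $H^i(\Sigma,v^*G)=H^i(R,G)$ for every holomorphic vector bundle $G$ on $R$. In particular $H^1(v^*TC)=H^1(v^*TR)=0$.

Choose an invariant space $E$ of vertical forms which spans the cokernel of the vertical operator. It is then an obstruction space for $u$ both as a map to $\E$ and as a map to $\E|_R$. Transport $E$ to nearby maps by a connection on $T^{vert}\E$. Applying $dp$ to $\bar\partial u'\in E$ gives $\bar\partial(p\circ u')=0$, which proves (1).

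The vertical operator is onto modulo $E$, so $D_u^{-1}(E)\to H^0(v^*TC)$ is onto. Next, $H^0(v^*TC)$ surjects onto the space of sections of the normal bundle of $R$, which is the tangent space of the deformation space. This gives the submersion. Its fiber over $R'$ consists of the maps to $\E|_{R'}$ which solve the same equation, and (2) follows.
\end{proof}

The obstruction spaces of the Kuranishi structure are sums of transported spaces, so they are vertical when the summands are. We use such charts wherever the lemma applies.

\subsection{Definition of Seidel Operators}
\begin{defn}
Let $k=2$. The {\em Seidel operator} of $\E$ is the $\Lambda$-linear map $\cS_\E:H^*(I\E_1;\Lambda)\to H^*(I\E_2;\Lambda)$ determined, through Poincar\'e duality, by
$$(\cS_\E(a),b)=\langle a,b\rangle_\E\qquad\text{for all }b\in H^*_c(I\E_2).$$
\end{defn}

Now let $\gamma$ be a family of based loops over a connected K\"ahler manifold $W$ of finite type. Equip $W\times\PP^1$ with constant sections, each lying in one of the two open hemispheres. The bundle $\E_\gamma$ is trivialized along them. For $a_i\in H$, define $[a_1,\dots,a_k]_\gamma\in H^*(W;\Lambda)$ by
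$$\int_W[a_1,\dots,a_k]_\gamma\cup\eta=\langle a_1,\dots,a_{k-1},a_k\cup\eta\rangle_{\E_\gamma}\qquad\text{for all }\eta\in H^*_c(W).$$
The positions of the sections do not matter, because the two trivializations agree over $1\in S^1$. We extend the brackets, the pairing and $*$ linearly over $H^*(W;\Lambda)$, with Koszul signs. Define $\Phi_\gamma(a_1,\dots,a_k)\in H\otimes H^*(W;\Lambda)$ by
$$(\Phi_\gamma(a_1,\dots,a_k),b)=[a_1,\dots,a_k,b]_\gamma .$$

\begin{defn}
The {\em Seidel class} $\cS(\gamma)\in QH^*_{orb}(\X,\Lambda)\otimes H^*(W)$ is the value of $\Phi_\gamma$ on the empty list.
\end{defn}

By the dimension formula, $\cS(\gamma)$ is even and has total orbifold degree zero. When $W$ is a point, it is the Seidel element of \cite[\S 3.4]{TW}.

\begin{thm}\label{axioms}
\hfill
\begin{enumerate}
\item {\bf Restriction property}: The operator $\cS_\E$ is $H^*(W)$-linear, and
$$\cS_\E(a)|_w=\cS_{\E_w}(a|_w)\qquad\text{for }w\in W^\circ.$$
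The brackets, and hence $\cS(\gamma)$, commute with pullback by smooth maps $\phi:W'\to W$.
\item {\bf Composition property}: For families of based loops $\gamma,\gamma'$ over $W$,
$$\cS(\gamma\gamma')=\cS(\gamma)*\cS(\gamma'),\qquad \cS_{\E_\gamma}(a)=\cS(\gamma)*a.$$
\item {\bf Triviality property}: $\cS(e)=1$.
\end{enumerate}
\end{thm}

The proof occupies Section \ref{secproofs}.

\begin{cor}\label{ringhom}
Theorem \ref{mainA}(1) holds. Moreover, $\cS_{\E_w}$ is invertible for every $w\in W^\circ$.
\end{cor}
\begin{proof}
Pulling back along two inclusions of $W$ in $W\times\C$ shows that $\cS(\gamma)$ depends only on the homotopy class of $\gamma$. Every connected finite complex $Z$ is homotopy equivalent to an open subset of finite type in some $\C^m$. Theorem \ref{axioms} therefore gives group homomorphisms
$$[Z,\Omega Ham(\X,\omega)]\to\big(QH^*_{orb}(\X,\Lambda)\otimes H^*(Z)\big)^\times$$
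which are natural in $Z$. For $c\in H_*(Z)$, let $\cS(\gamma_*c)$ be the slant product of $\cS(\gamma)$ with $c$. This is well defined, since homology is the colimit over finite subcomplexes.

The Pontryagin product of $\gamma_*c$ and $\gamma'_*c'$ is the image of $c\times c'$ under the family $pr_1^*\gamma\cdot pr_2^*\gamma'$ over $Z\times Z'$. So $\cS$ is multiplicative, and it is unital by the triviality property. Finally, $\E_w\cong\E_\gamma$ for a single loop $\gamma$, and $\cS(\gamma)*\cS(\gamma^{-1})=1$.
\end{proof}

\section{Restriction, Composition and Triviality properties}\label{secproofs}
\subsection{Proof of Restriction}
The maps $\pi p\circ ev_1$ and $\pi p\circ ev_2$ agree on the moduli space. On small charts they are therefore homotopic through short geodesics. Hence a class pulled back from $W$ can be moved from one insertion to the other, which proves linearity.

Over $W^\circ$, a stable map in a section class has degree one onto a fiber $C_w$. This fiber has trivial normal bundle, and its deformations are the nearby fibers. By Lemma \ref{charts}, each chart $V$ has a submersion $g:V\to W^\circ$, equal to $\pi p\circ ev_i$ for all $i$, and the fibers $g^{-1}(w)$ form a Kuranishi structure for $\E_w$. The orientations agree, as $W$ is complex.

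Fix $w\in W^\circ$. Choose transversal multisections on the fibers $g^{-1}(w)$, and extend them to transversal multisections on the charts, as in \cite[\S\S 3, 6]{FO}. Their zero set meets $g^{-1}(w)$ transversally, in the virtual cycle of $\E_w$. Let $i_w$ be the inclusion of the fiber of $I\E_2$ over $w$. For $b\in H$, the class $i_{w*}b$ is the product of $b$ with the Thom class of $w\in W$. Thus
$$(\cS_\E(a)|_w,b)=\langle a,i_{w*}b\rangle_\E=\langle a|_w,b\rangle_{\E_w}=(\cS_{\E_w}(a|_w),b).$$
Here the term of a class $\sigma$ in $\E$ matches the sum over the section classes in $\E_w$ that map to $\sigma$. All of these have the same weight as $\sigma$.

For $\E_\gamma$ we have $W^\circ=W$. Give $\E_{\phi^*\gamma}$ the pulled-back connection, fiberwise almost complex structure and obstruction spaces. Its part over $w'$ is the almost complex orbifold $(\E_\gamma)_{\phi(w')}$. By Lemma \ref{charts}, its charts are the fiber products $V\times_WW'$. Generic multisections on $V$ remain transversal on $V\times_WW'$. The virtual chain over $W'$ is then the transverse pullback of the one over $W$, and the brackets correspond under $\phi^*$. \qed

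\subsection{Degeneration of Hamiltonian Orbifiber Bundles}\label{secdeg}
\begin{prop}\label{glue}
For lists $\mathbf a,\mathbf b$ of classes in $H$, not both empty,
$$[\mathbf a,\mathbf b]_{\gamma\gamma'}=(\Phi_\gamma(\mathbf a),\Phi_{\gamma'}(\mathbf b))=[\Phi_\gamma(\mathbf a),\mathbf b]_{\gamma'}.$$
\end{prop}
\begin{proof}
The second equality follows from the definition of $\Phi_{\gamma'}$. For the first, consider the surface
$$\cT=\{(\tau,y_0,y_1)\in\C\times\PP^1\times\PP^1:\ |\tau|<1,\ y_1=\tau y_0\}.$$
Its fiber over $\tau=0$ is the union of the curves $R_0=\{y_1=0\}$ and $R_1=\{y_0=\infty\}$, each of self-intersection $-1$. The regions $\{|y_0|\le1\}$ and $\{|y_1|\ge1\}$ of $\cT$ are disjoint. Take product bundles over these two regions and over the region between them. Glue them by $\gamma(w,y_0)$ along $|y_0|=1$, and by $\gamma'(w,y_1)$ along $|y_1|=1$. This gives a Hamiltonian orbifiber bundle $\Y\to W\times\cT$. It restricts to $\E_\gamma$ over $W\times R_0$, to $\E_{\gamma'}$ over $W\times R_1$, and to a bundle isomorphic to $\E_{\gamma\gamma'}$ over each real $\tau>0$.

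Insert the classes $\mathbf a$ along distinct sections $y_0=\mathrm{const}$ in the first region, and the classes $\mathbf b$ along distinct sections $y_1=\mathrm{const}$ in the second. Add four untwisted marked points $p_1,\dots,p_4$ with insertion $1$ along the further sections
$$y_0=0,\qquad y_0=\tfrac12,\qquad y_1=2,\qquad y_1=\infty.$$
By the divisor axiom, such insertions do not change the brackets. A stable map in a section class which lies over $(w,\tau)$ and satisfies these constraints has cross-ratio $\lambda=\tau/4$, where $\lambda=0$ is the boundary point $(12|34)$.

Multiply one insertion by $\eta\in H^*_c(W)$, and insert also the point class of $\Mbar_{0,4}$ with support in $|\lambda|\le1/8$. This problem is confined. We compute the weighted sum of its invariants over all section classes in two ways.

First place the point at $\lambda=1/16$. By Lemma \ref{charts}(1), the identity $\lambda=\tau/4$ holds also on the constrained charts. So we are imposing $\tau=1/4$. By Lemma \ref{charts}(2), as in the proof of the restriction property, the result is $\int_W[\mathbf a,\mathbf b]_{\gamma\gamma'}\cup\eta$.

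Next place the point at $\lambda=0$ and apply the splitting axiom. In a contributing pair $(u_0,u_1)$, each map meets two disjoint sections, so it has nonconstant projection to $\cT$. Hence $u_0$ has degree one onto some $\{w\}\times R_0$, and $u_1$ has degree one onto $\{w\}\times R_1$. The points carrying $\mathbf a$ must lie on $u_0$, and those carrying $\mathbf b$ on $u_1$.

The curve $\{w\}\times R_i$ has normal bundle $\mathcal O^{\dim_\C W}\oplus\mathcal O(-1)$, and it deforms only by moving $w$. By Lemma \ref{charts}, the charts for $u_0$ and $u_1$ are thus the charts for maps to $\E_\gamma$ and $\E_{\gamma'}$. Finally, $I\E_\gamma$ and $I\E_{\gamma'}$ meet transversally in $I\Y$ along $W\times I\X$. So the class of the graph of $\mathcal I$ restricts on $I\E_\gamma\times I\E_{\gamma'}$ to the class which constrains both extra points to lie over the node, over the same point of $W$, and on the graph of $\mathcal I$ in $I\X\times I\X$. The result is $\int_W(\Phi_\gamma(\mathbf a),\Phi_{\gamma'}(\mathbf b))\cup\eta$.
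\end{proof}

\subsection{Proof of Composition and Triviality}
\begin{lem}\label{three}
We have $[a,b,c]_e=(a*b,c)$.
\end{lem}
\begin{proof}
By the restriction property we may assume that $W$ is a point. Use a product almost complex structure on $\X\times\PP^1$. A genus zero nodal curve with three marked points has exactly one holomorphic map of degree one to $\PP^1$ taking these points to $0,1,\infty$. The component which is not contracted has at least three special points. Forgetting this map is therefore a bijection from constrained stable maps of class $(A,1)$ to three-pointed stable maps to $\X$ of class $A$. Pull back the obstruction spaces from $\X$. By Lemma \ref{charts}, the same bijection identifies the charts. The three constraints are transverse, as one sees from the action of $PSL(2,\C)$.
\end{proof}

Apply Proposition \ref{glue} with $\mathbf a$ empty and $\gamma'=e$. By Lemma \ref{three},
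$$[a,b]_\gamma=[\cS(\gamma),a,b]_e=(\cS(\gamma)*a,b),$$
that is, $\cS_{\E_\gamma}(a)=\cS(\gamma)*a$. A second application gives
$$(\cS(\gamma\gamma'),b)=[\cS(\gamma),b]_{\gamma'}=(\cS(\gamma')*\cS(\gamma),b).$$
Seidel classes are even, so they commute. This proves the composition property.

For triviality, again take $W$ to be a point and $J$ a product. No negative power of $t$ occurs in $\cS(e)$, and only constant sections contribute to $t^0$. A sphere with one orbifold point has trivial orbifold fundamental group, so a constant map from it is representable only if that point is untwisted. The constant sections are regular and are parametrized by $\X$. Hence $\varepsilon=1-\cS(e)$ contains only positive powers of $t$. The composition property gives $\varepsilon*\varepsilon=\varepsilon$. Comparing lowest powers of $t$ yields $\varepsilon=0$. This completes the proof of Theorem \ref{axioms}. \qed

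\section{Connectedness property}\label{secconn}
This section is devoted to Theorem \ref{mainD}. Fix a compact simply connected manifold $B$ with base point $b_0$. We work with compactly generated spaces, and write $Y_{hS^1}$ for the Borel construction of an $S^1$-space $Y$.

\subsection{Proof of Connectedness: set-up}
Let $\cL$ be the universal cover of the free loop space of $B$. A point $c\in\cL$ is a loop $\theta\mapsto c(\theta)$, $\theta\in S^1\subset\C$, together with a homotopy class of capping disc. The circle acts by rotation, with $(\theta'c)(\theta)=c(\theta\theta')$.

The constant loops with constant cappings form a fixed subspace $B\subset\cL$. For each $\alpha\in\pi_2(B)$, the constant loop at $b_0$ capped by $\alpha$ is a fixed point $o_\alpha$. Put $L=\cL_{hS^1}$, which is simply connected. The fixed points give maps
$$j:B\times BS^1\to L,\qquad j_\alpha:BS^1\to L.$$
We write $z$ for the generator of $H^2(BS^1)$ and for its pullbacks.

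\begin{lem}\label{dense}
The maps $j_\alpha^*:H^*(L)[z^{-1}]\to\Q[z^{\pm1}]$, for $\alpha\in\pi_2(B)$, are jointly injective.
\end{lem}
\begin{proof}
Write $\Q[V]$ for the free graded commutative algebra on $V$, and let $(\Q[V],d)$ be the minimal model of $B$, so that $V=V^{\ge2}$. Let $\bar V$ be a copy of $V$ with $|\bar v|=|v|-1$, and let $s$ be the derivation with $sv=\bar v$ and $s\bar v=0$. By \cite{VB}, the Borel construction of the free loop space has the minimal model
$$\Q[z]\otimes\Q[V\oplus\bar V],\qquad \delta z=0,\quad\delta v=dv+z\bar v,\quad\delta\bar v=-s(dv).$$
This space is nilpotent of finite type, and $L$ is its universal cover. So the minimal model $A$ of $L$ is the quotient by the generators of degree one, which are the $\bar v$ with $v\in V^2$.

In $A$ we have $\delta V^2=0$. In $A[z^{-1}]$, the formula $\bar v=z^{-1}(\delta v-dv)$ lets us replace each remaining generator $\bar v$ by $\delta v$. Thus
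$$A[z^{-1}]=\Q[z^{\pm1}]\otimes\Q[V^2]\otimes\Q[V^{\ge3}\oplus\delta V^{\ge3}]$$
as differential algebras, and the last factor has cohomology $\Q$. Let $v_1,\dots,v_m$ be a basis of $V^2$, and put $X_i=v_i/z$. We obtain
$$H^*(L)[z^{-1}]=\Q[z^{\pm1}][X_1,\dots,X_m].$$
The map $j_\alpha^*$ is evaluation at a point $X(\alpha)\in\Q^m$. It remains to show that these points are Zariski dense.

Make the same constructions for $\C P^\infty$ in place of $B$. In that case $j$ is a weak equivalence. Let $\hat x$ be the class with $j^*\hat x=c_1\otimes1$. For $k\in\Z$, linearize $\mathcal O(k)\to\PP^1$ for the rotation action with weight $0$ at $\infty$. The weight at $0$ is $\pm k$, with a sign independent of $k$. Choose a classifying map $(\PP^1)_{hS^1}\to\C P^\infty$ which sends $\{\infty\}\times BS^1$ to the base point. Restrict it to the circles $|y|=r$, capped by the discs $|y|\le r$, for $0\le r\le\infty$. This gives a homotopy from $j\circ(\pm k,Id)$ to $j_k$. After adjusting the sign of $\hat x$, we have $j_k^*\hat x=kz$.

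Now represent a basis of $\mathrm{Hom}(\pi_2(B),\Z)$ by based maps $\xi_1,\dots,\xi_m:B\to\C P^\infty$. The pullback of $\hat x/z$ by the map that $\xi_i$ induces on Borel constructions has degree zero. It is therefore a polynomial $P_i(X_1,\dots,X_m)$, and by naturality $P_i(X(\alpha))=\xi_i(\alpha)$. So a polynomial map carries the set of points $X(\alpha)$ onto $\Z^m$. The Zariski closure of this set must then have dimension $m$.
\end{proof}

\subsection{A Criterion for Splitting}
Let $A$ be a $\Z$-graded commutative differential algebra, and let $G=\bigoplus_{r\ge0}G^r$ be a graded vector space of any dimension. A {\em triangular module} is a differential $A$-module $M=A\otimes G$ with $\delta G^r\subset M_{<r}:=A\otimes G^{<r}$. We call it {\em split} if, for all $r$ and all $g\in G^r$, the cocycle $\delta g$ is exact in $M_{<r}$. Equivalently, $g+M_{<r}$ contains a cocycle. This property is preserved by base change along any morphism $A\to A'$.

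\begin{lem}\label{descent}
Let $A\to A_\alpha$ be a family of morphisms which is jointly injective on cohomology. If every $A_\alpha\otimes_AM$ is split, then $M$ is split.
\end{lem}
\begin{proof}
Suppose inductively that the elements $g_i$ of a homogeneous basis of $G^{<r}$ have been corrected to cocycles $\tilde g_i$. These form a basis of $M_{<r}$ over $A$, and of $A_\alpha\otimes_AM_{<r}$ over $A_\alpha$. Hence their classes are bases of the cohomologies over $H(A)$ and $H(A_\alpha)$. For $g\in G^r$, write $[\delta g]=\sum c_i[\tilde g_i]$ in $H(M_{<r})$, with $c_i\in H(A)$. By hypothesis each $c_i$ maps to zero in every $H(A_\alpha)$. So $c_i=0$.
\end{proof}

Let $F\to E\to Y$ be a Serre fibration with $F$ path connected. Suppose that $Y$ is simply connected with finite Betti numbers, and let $A$ be its minimal model. We recall the following from \cite[\S\S 6, 7, 15]{FHT}. The polynomial forms on $E$ have a minimal semifree resolution $M=A\otimes H^*(F)$ over $A$. The projection $M\to M/A^{>0}M=H^*(F)$ induces restriction to the fiber. Pulling back the fibration to another such base corresponds to base change of $M$. No finiteness assumption on $F$ is needed.

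Since $A^0=\Q$ and $A^1=0$, the module $M$ is triangular, and its part of degree $r$ lies in $H^r(F)\oplus M_{<r}$. Therefore $M$ is split if and only if the fibration is c-split.

\begin{prop}\label{criterion}
Let $E\to L$ be a Serre fibration with path connected fiber. If $j_\alpha^*E$ is c-split for every $\alpha\in\pi_2(B)$, then $j^*E$ is c-split. In particular, $E|_B$ is c-split.
\end{prop}
\begin{proof}
Let $M$ be the model of $E$ over the minimal model $A$ of $L$. Represent $j_\alpha$ and $j$ by morphisms $A\to\Q[z]$ and $A\to\Q[V][z]$. They fix $z$, because the targets vanish in degree one.

By hypothesis, $M$ splits after base change along each of the maps $A\to\Q[z]\to\Q[z^{\pm1}]$. By Lemmas \ref{dense} and \ref{descent}, it splits over $A[z^{-1}]$. Hence it splits over $\Q[V][z^{\pm1}]$. The map $H^*(B)[z]\to H^*(B)[z^{\pm1}]$ is injective, so by Lemma \ref{descent} it splits over $\Q[V][z]$.
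\end{proof}

\subsection{Fillings by Nodal Discs}
\begin{defn}
A {\em loop datum} $(Y,N,\ell)$ consists of a path connected space $Y$, a Hermitian line bundle $N\to Y$, and an $S^1$-equivariant map $\ell:S(N)\to\cL$. A {\em filling} of it consists of a chain over $Y$ with $N_n=N$ and a continuous map $f:D\to B$ such that
$$f\circ0=b_0,\qquad f(\nu)=\ell(\nu)(1)\quad\text{for }\nu\in\partial D=S(N).$$
\end{defn}

Let $P(Y)$ be the space of pairs $(\nu,c)$, where $\nu\in S(N)$ and $c=(c_s)_{0\le s\le1}$ is a path in $\cL$ with $c_0=\ell(\nu)$. The map $(\nu,c)\mapsto c_1$ is an equivariant fibration $P(Y)\to\cL$. Its fibers are path connected, because $S(N)$ is path connected and $\cL$ is simply connected.

Let $F^\alpha(Y)$ be the fiber over $o_\alpha$. The circle acts on it, and it maps equivariantly to $S(N)$. So it is a principal circle bundle over $Q^\alpha(Y):=F^\alpha(Y)/S^1$.

Suppose that a filling is given, and that $(\nu,c)\in P(Y)$ ends at a constant loop, with any capping. Consider the fiber of $C\to Y$ over the base point of $\nu$. Its part $|y_n|\ge1$ is parametrized by $y_n=r\theta\nu$, and we extend $f$ over this part by
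\begin{equation}\label{cap}
f_{\nu,c}(r\theta\nu)=c_{1-1/r}(\theta),\qquad 1\le r\le\infty,\quad\theta\in S^1.
\end{equation}
By equivariance of $\ell$, this agrees with $f$ at $r=1$. The extended map $f_{\nu,c}$ depends continuously on $(\nu,c)$ and sends $\infty$ to the value of $c_1$. It is unchanged when $(\nu,c)$ is replaced by $(\theta'\nu,\theta'c)$.

\begin{lem}\label{step}
Let $(Y,N,\ell)$ be a loop datum that has a filling. It extends along a closed inclusion $Y\subset Y^+$ to a loop datum $(Y^+,N^+,\ell^+)$ such that:
\begin{enumerate}
\item $(Y^+,N^+,\ell^+)$ has a filling;
\item for every $\alpha$, the inclusion $F^\alpha(Y)\to F^\alpha(Y^+)$ factors up to homotopy through the projection $F^\alpha(Y)\to Q^\alpha(Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Y^+$ be the double mapping cylinder of
$$Y\longleftarrow\coprod_\alpha F^\alpha(Y)\longrightarrow\coprod_\alpha Q^\alpha(Y).$$
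Write $(\nu,c,s)$ for points of the cylinder, with the end $s=0$ attached to $Y$. The space $Y^+$ is path connected. Sending $(\nu,c,s)$ to the base point of $\nu$ defines a retraction $\rho:Y^+\to Y$.

Let $N^+$ be $N$ over $Y$, and the trivial bundle over the cylinder and over the spaces $Q^\alpha(Y)$. At $(\nu,c,0)$, glue $1\in\C$ to $\nu$. Extend $\ell$ by
$$\ell^+((\nu,c,s),\theta)=\theta c_s,$$
and by the constant $o_\alpha$ over $Q^\alpha(Y)$. These definitions match at $s=0$ because $\ell$ is equivariant, and at $s=1$ because $o_\alpha$ is fixed.

To prove (1), define $\tau:\rho^*N\to N^+$ to be the identity over $Y$, the map $\nu\mapsto1-s$ at $(\nu,c,s)$, and zero over $Q^\alpha(Y)$. Consider the chain
$$\rho^*N_0\to\cdots\to\rho^*N_n\xrightarrow{\ \tau\ }N^+,$$
and let $D^+=\{|y_{n+1}|\le1\}$ in its curve. Forgetting $y_{n+1}$ maps $D^+$ to $\rho^*C$, and over $Y$ it identifies $D^+$ with $D$. Define $f^+$ by composing this map with $f$ over $Y$, and with $f_{\nu,c}$ over $(\nu,c,s)$. The definition makes sense over $Q^\alpha(Y)$, since $f_{\nu,c}$ depends only on the orbit of $(\nu,c)$. Thus $f^+$ is continuous, and $f^+\circ0=b_0$.

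Over $(\nu,c,s)$, the boundary point $y_{n+1}=\theta$ has $y_n=\theta\nu/(1-s)$, which is $\infty$ when $s=1$. By \eqref{cap}, the value of $f^+$ there is $c_s(\theta)=(\theta c_s)(1)$. This is the required boundary condition.

To prove (2), consider the homotopy $F^\alpha(Y)\times[0,1]\to F^\alpha(Y^+)$ given by
$$((\nu,c),s)\longmapsto\big(((\nu,c,s),1),\ c|_{[s,1]}\big),$$
where the path is reparametrized linearly. At $s=0$ it is the inclusion. At $s=1$ the path is constant, and the value depends only on the class of $(\nu,c)$ in $Q^\alpha(Y)$.
\end{proof}

\subsection{Proof of Connectedness: conclusion}
\begin{proof}[Proof of Theorem \ref{mainD}]
Let $Y_0$ be a point, with $\ell$ constant at $o_0$. It is filled by the constant disc. Put $Y_{i+1}=Y_i^+$ and $Y_\infty=\bigcup_iY_i$. Then $Y_\infty$ carries a loop datum, and each compact subset of $Y_\infty$ lies in some $Y_i$.

We claim that $H_*(F^\alpha(Y_\infty))\to H_*(Q^\alpha(Y_\infty))$ is injective. A class in the kernel comes, for some $i$, from a class in $F^\alpha(Y_i)$ that vanishes in $Q^\alpha(Y_i)$. By Lemma \ref{step}(2) it vanishes in $F^\alpha(Y_{i+1})$, which proves the claim.

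Consider the Serre fibration $P(Y_\infty)_{hS^1}\to L$. Its pullback by $j_\alpha$ is $F^\alpha(Y_\infty)_{hS^1}\to BS^1$, whose total space is weakly equivalent to $Q^\alpha(Y_\infty)$. By the claim, this pullback is c-split. Proposition \ref{criterion} now shows that $P(Y_\infty)|_B\to B$ is c-split. In particular, it is surjective on homology.

Choose a connected finite complex $Z$ and a map $(\nu,c):Z\to P(Y_\infty)|_B$ such that $c_1:Z\to B$ is surjective on homology. This map lands in some $P(Y_i)$. Pull back a filling of $Y_i$ to $Z$, and extend it by \eqref{cap}. We obtain a chain over $Z$ and a map $f:C_Z\to B$ with $f\circ0=b_0$ and $f\circ\infty=c_1$. Lemma \ref{thicken} finishes the proof.
\end{proof}

\section{Splitting property}\label{secsplit}
\begin{proof}[Proof of Theorem \ref{mainB}]
By the Leray--Hirsch theorem, it suffices to show that $H_*(I\X)\to H_*(I\E)$ is injective. Homology has compact supports, so we may assume that $B$ is compact, possibly with boundary.

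We first reduce to a simply connected base. Replace $B$ by its normal disc bundle in a Euclidean space of large dimension. Then $\pi_1(B)$ is normally generated by finitely many disjoint embedded circles in $\partial B$ with trivial normal bundles. Since $Ham(\X,\omega)$ is connected by smooth paths, $\E$ is trivial near these circles. So it extends over $2$-handles attached along them. Injectivity over the enlarged base implies injectivity over the original one. We may thus assume that $B$ is simply connected.

Take $C\to W$ and $f:C\to B$ from Theorem \ref{mainD}. Put $\E'=f^*\E$ and fix $w\in W^\circ$. As $f\circ x_1$ is null-homotopic, every $a\in H$ on the fiber over $w$ extends to a class $\tilde a\in H^*(I\E'_1)$. By the restriction property,
$$\cS_{\E'}(\tilde a)|_w=\cS_{\E'_w}(a).$$
The operator $\cS_{\E'_w}$ is invertible by Corollary \ref{ringhom}. Hence the restriction $H^*(I\E'_2)\to H$ is surjective after tensoring with $\Lambda$, and therefore surjective. So $I\E'_2=(f\circ x_2)^*I\E$ is c-split, and its Serre spectral sequence degenerates at $E_2$.

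The map $f\circ x_2$ induces a morphism from the spectral sequence of $I\E$ to that of $I\E_2'$. On $E_2$ it is the injection $H^*(B)\otimes H\to H^*(W)\otimes H$. By induction on $r$, the differential $d_r$ of $I\E$ vanishes and the morphism remains injective on $E_{r+1}$. So $I\E$ is c-split.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainC}]
Injectivity of $H_*(X)\to H_*(E)$ can be checked over finite connected subcomplexes of $B$. A Hamiltonian bundle over a finite complex is a restriction of a smooth Hamiltonian bundle over a manifold \cite[Lemma 2.1]{LM}. Now apply Theorem \ref{mainB} and the Leray--Hirsch theorem.
\end{proof}

\begin{rmk}
For a manifold fiber, the invertibility of $\cS_{\E'_w}$ is McDuff's theorem \cite{M}. So from Section \ref{secproofs}, Corollary \ref{mainC} needs only the restriction to one smooth fiber.
\end{rmk}

\begin{cor}\label{iso}
Theorem \ref{mainA}(2) holds.
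\end{cor}
\begin{proof}
By Theorem \ref{mainB}, each $H^*(I\E_i;\Lambda)$ is a free $H^*(W;\Lambda)$-module of finite rank. Restriction to $w\in W^\circ$ identifies its quotient by the nilpotent ideal $H^{>0}(W;\Lambda)$ with $H\otimes\Lambda$. By Theorem \ref{axioms}, $\cS_\E$ is a module map which induces on these quotients the multiplication by the Seidel element of $\E_w$. This element is a unit, so $\cS_\E$ is an isomorphism.
\end{proof}

\end{document}
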